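\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\H{\mathbb{H}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\A{\mathsf{A}}
\def\q{\mathfrak{q}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}

\begin{document}

\title{CLE(4) explorations on critical Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $\SLE_4^{\langle\mu\rangle}(-2)$ process follows a level line of a Gaussian free field, its trunk, and traces the $\CLE_4$ loops that this line meets. Miller, Sheffield and Werner described how the analogous explorations of $\CLE_\kappa$ cut up an independent Liouville quantum gravity surface when $\kappa\neq4$. We settle the critical case $\kappa=4$ on the quantum half-plane, for every $\mu$.

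Write $\mu=\pi\tan c$ and run the trunk at unit quantum speed. We show that the left and right boundary lengths are independent Cauchy processes with scale $\cos c$ and drifts $\pm\sin c$, that their jumps correspond to independent critical quantum disks, and that these data determine the surface and the curve.

The proof is based on Lehmkuehler's approximation of $\CLE_4$ explorations by $\CLE_\kappa$ explorations whose asymmetry vanishes as $\kappa\uparrow4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the results}

Suppose that a conformal loop ensemble $\CLE_\kappa$ is drawn on an independent Liouville quantum gravity (LQG) surface with parameter $\sqrt\kappa$ and is revealed along a Markovian curve. The pieces cut out by the curve are then independent given their boundary lengths, and these lengths are the jumps of L\'evy processes. Miller, Sheffield and Werner proved this for $\kappa\in(8/3,4)$ in \cite{MSW22} and for $\kappa\in(4,8)$ in \cite{MSW21}. Neither paper covers $\kappa=4$, where the loops are level lines of the Gaussian free field (GFF) and LQG is critical. This case is our subject.

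We first describe the curves, which were introduced in \cite{She09} and studied in \cite{MSW17}. They run from $0$ to $\infty$ in $\H$ and consist of a \emph{trunk} $\eta$ together with the CLE loops met by $\eta$. Each loop is traced when it is first met, starting and ending at a point called its \emph{root}. For $\kappa\in(8/3,4)$ the exploration $\gamma$ is an $\SLE_\kappa^\beta(\kappa-6)$, where $(1+\beta)/2$ is the probability that a loop is put on the right of the trunk. For $\kappa=4$ this probability must be $1/2$, but there is another parameter $\mu\in\R$. If $B$ is a standard Brownian motion with local time $l$ at $0$, then $\SLE_4^{\langle\mu\rangle}(-2)$ is the Loewner chain driven by
\[
\xi=2B+O,\qquad\text{where}\quad O_t=\mu l_t-\mathrm{p.v.}\int_0^t\frac{ds}{B_s}\;.
\]
In both cases we parametrize $\gamma$ by capacity, write $K_t$ and $g_t$ for its hulls and Loewner maps, and set $f_t=g_t^{-1}(\cdot+\xi_t)$.

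We call the components of $\H\setminus\gamma$ \emph{cells}. A cell $U$ is swallowed at a time $t(U)$, and we mark the boundary point (prime end) at which $\gamma$ closes it off. A cell is either the inside of a loop, in which case we call it a loop too, or it is a \emph{bubble} that the trunk disconnects from infinity. It lies on the left or on the right, so there are four \emph{types} of cells.

Let $(\H,h,0,\infty)$ be an independent quantum half-plane, let $\nu_h$ be its boundary length measure, and let $P_\ell$ be the law of a quantum disk with boundary length $\ell$ and one marked boundary point (see Section \ref{sec:lqg}). Each cell $U$ is now a marked quantum surface, with boundary length $\ell(U)$. At a time $t$ when no loop is being traced, the \emph{unexplored surface} is $(\H\setminus K_t,h,\gamma(t),\infty)$. If $h_t$ is its field in the coordinate $f_t$, then the change in its right boundary length is
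\begin{equation}\label{eq:R}
R=\nu_{h_t}([0,g_t(x)-\xi_t])-\nu_h([0,x])\quad\text{for all large integers $x$},
\end{equation}
and $L$ is defined in the same way on the left. The following is \cite[Theorem 1.5]{MSW22}, together with the stationarity and boundary length statements proved with it (these are collected in \cite[Theorem 2.4]{Mil21}).

\begin{thm}[\cite{MSW22}]\label{thm:msw}
Let $\kappa\in(8/3,4)$, $\alpha=4/\kappa$ and $\beta\in[-1,1]$. Measure time by a suitable multiple $s$ of the quantum natural time of the trunk.
\begin{enumerate}[(i)]
\item At each fixed time, the unexplored surface is a quantum half-plane, independent of the point process of the cells swallowed so far.
\item The cells of the four types form independent Poisson point processes with intensities $a\,ds\,\ell^{-1-\alpha}d\ell\,P_\ell$. Here $a=1$ for bubbles, $a=-(1-\beta)\cos(\pi\alpha)$ for left loops and $a=-(1+\beta)\cos(\pi\alpha)$ for right loops.
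\item $L$ and $R$ are independent centred $\alpha$-stable processes. Their upward jumps are the lengths of the loops, and their downward jumps the lengths of the bubbles, on the respective side.
\end{enumerate}
\end{thm}

For $\kappa=4$ the trunk is a simple curve. We call the components of $\H\setminus\eta$ \emph{beads}, and the boundary measures of the beads on either side give a quantum length to $\eta$. Our main result uses this length as time.

\begin{thm}\label{thm:main}
Let $c\in(-\pi/2,\pi/2)$ and $\mu=\pi\tan c$, and draw an $\SLE_4^{\langle\mu\rangle}(-2)$ on an independent critical quantum half-plane. The quantum lengths of the trunk seen from its two sides agree, and they parametrize it by $u\in[0,\infty)$. With this clock the following hold.
\begin{enumerate}[(i)]
\item At each fixed time, the unexplored surface is a critical quantum half-plane, independent of the point process of the cells swallowed so far.
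\item The cells of the four types form independent Poisson point processes, each with intensity $\pi^{-1}\cos(c)\,du\,\ell^{-2}d\ell\,P_\ell$.
\item The boundary length processes have the versions
\[
L_u=\cos(c)\,C_u+u\sin(c),\qquad R_u=\cos(c)\,C'_u-u\sin(c),
\]
where $C,C'$ are independent Cauchy processes with $\E(e^{i\theta C_u})=\E(e^{i\theta C'_u})=e^{-u|\theta|}$. Their jumps correspond to cells as in Theorem \ref{thm:msw}.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:meas}
The decorated quantum surface $(\H,h,\gamma,0,\infty)$ is almost surely determined by $(L,R)$ and the marked quantum disks attached to the jumps.
\end{thm}

Aru, Holden, Powell and Sun \cite{AHPS23} obtained a critical mating of trees theorem in which the encoding does not determine the decorated surface. They asked in \cite[Section 1.1]{AHPS23} whether there is a natural theorem of this type at $\kappa=4$ with measurability in both directions. Theorems \ref{thm:main} and \ref{thm:meas} give one for each $c$. Like the mating of trees of disks in \cite[Section 1.4]{DMS21}, it uses the disks and not only their lengths.

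\subsection{The height of a level line as an angle}

Consider a Dirichlet GFF that is independent of $h$, normalized so that the height gap across a level line is $\pi$. It determines a $\CLE_4$ and a level line from $0$ to $\infty$ at each height $c\in(-\pi/2,\pi/2)$. By \cite{MSW17} and the main result of \cite{Leh21}, attaching to this line the loops that it meets produces an $\SLE_4^{\langle\pi\tan c\rangle}(-2)$. So the parameter $c$ above is the height of the level line, and Theorem \ref{thm:main} says that it acts as a rotation of the characteristic exponent:
\[
\E(e^{i\theta L_u})=\exp(-u\theta e^{-ic}),\qquad \E(e^{i\theta R_u})=\exp(-u\theta e^{ic})\qquad\text{for }\theta\ge0 .
\]
It also follows that the first $u$ units of the level line meet asymptotically $2u\cos(c)/(\pi\epsilon)$ loops of quantum length at least $\epsilon$, as $\epsilon\to0$. When $c\uparrow\pi/2$ the pair $(L_u,R_u)$ tends to $(u,-u)$, as one expects for a curve that runs along $\R_+$.

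\subsection{Outline and related work}

The main idea is taken from Lehmkuehler \cite{Leh21}, who used it to find the law of the trunk. A stable process whose index tends to $1$ keeps a drift in the limit if the asymmetry of its jumps vanishes at the right rate, and accordingly $\SLE_\kappa^\beta(\kappa-6)$ with $\beta=\mu(4/\kappa-1)$ approximates $\SLE_4^{\langle\mu\rangle}(-2)$. In \cite{Leh21} this is applied to a process of index $8/\kappa-1$ built from the driving function. We apply it simultaneously to the processes of index $4/\kappa$ in Theorem \ref{thm:msw}.

Critical LQG has been approached from the subcritical side before. Holden and Powell \cite{HP21} obtained in this way the welding of two half-planes along one $\SLE_4$. The paper \cite{AHPS23} treats the uniform exploration of $\CLE_4$, which is not a curve and has no left and right sides; see also \cite{Kam23}. Ang and Gwynne \cite{AG23} showed that the insides of the $\CLE_4$ loops in a critical disk are independent critical disks given their lengths. From these works we borrow the device of passing to the limit jointly in a field and its measures. Cauchy processes also appear in the peeling of the corresponding planar maps \cite{BCM18}.

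Section \ref{sec:cells} shows that the cells converge as domains. In Section \ref{sec:limit} we deduce a version of Theorem \ref{thm:main} in which time is measured by counting small cells. Section \ref{sec:meas} proves Theorem \ref{thm:meas}, using the removability of $\SLE_4$ \cite{KMS22}. In Section \ref{sec:trunk} we identify the counting clock with an explicit multiple of the length of the trunk.

\section{Convergence of the cells}\label{sec:cells}

\subsection{Background on explorations}

We fix $\mu\in\R$ and a sequence $\kappa_n\uparrow4$ with $\kappa_1$ close to $4$, and we pass to subsequences freely. Let $\alpha_n=4/\kappa_n$ and $\beta_n=\mu(\alpha_n-1)$. A superscript $n$ refers to $\gamma^n\sim\SLE_{\kappa_n}^{\beta_n}(\kappa_n-6)$, and objects without superscript refer to $\gamma\sim\SLE_4^{\langle\mu\rangle}(-2)$. We use the following facts from \cite{She09,SW05,MSW17}. The first two also hold for $\gamma^n$.

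\begin{enumerate}
\item[(E1)] The curve is continuous and scale invariant, and the pair $(\xi,O)$ of driving function and force point is strong Markov. Each excursion of $\xi-O$ from $0$ traces a simple loop. It is a right loop, traced counterclockwise, when $\xi>O$. Given the past at a time inside an excursion, the rest of the loop is a chordal $\SLE_\kappa$ from the tip to the force point, which is the root.

\item[(E2)] (Target invariance.) Let $\sigma$ be a stopping time, let $x\in\R\setminus\{\xi_\sigma,O_\sigma\}$ be determined by the past, and let $\psi$ be the automorphism of $\H$ sending $(\xi_\sigma,x,\infty)$ to $(0,\infty,\pm1)$. Consider the future of the curve until $g_\sigma^{-1}(x)$ is swallowed. Up to a time change, its image under $\psi\circ g_\sigma$ is an exploration with the same parameters and with force point started at $\psi(O_\sigma)$, stopped when it swallows $\psi(\infty)$.

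\item[(E3)] Let $Z$ be the zero set of $B$. The trunk $\eta=\gamma(Z)$ is traced in order and is an $\SLE_4(\rho,-2-\rho)$ for some $\rho\in(-2,0)$. In particular it is simple, and the beads are bounded Jordan domains. The curve $\gamma$ is transient, and its loops are disjoint from each other and from $\R$. Given $\eta$, the loops in different beads are independent. Their law in a bead is conformally invariant when the two ends of the bead are marked, and they touch $\eta$ in a set of zero harmonic measure \cite[Section 5]{MSW17}.
\end{enumerate}

Since $\gamma\cap\H$ is a countable union of arcs of $\SLE_4$ type, its Hausdorff dimension is at most $3/2$. Every subarc of $\eta$ contains the roots of infinitely many left loops and infinitely many right loops.

Call a point of a loop \emph{free} if it is not on $\eta$. As the loops are disjoint, $\eta$ contains no arc of a loop, so the free points are open and dense in each loop. By continuity and transience of $\gamma$, a free point has a neighbourhood that meets neither $\eta$ nor any other loop. Locally, the loop therefore separates its inside $U$ from a single bubble $U'$, which is swallowed after the loop is completed. We call $U$ and $U'$ the \emph{two cells at} the free point.

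Write $\zeta_x$ for the swallowing time of $x\in\R\setminus\{0\}$. The input from \cite{Leh21} is the following.

\begin{prop}[\cite{Leh21}]\label{prop:leh}
We have $(\xi^n,O^n)\to(\xi,O)$ in distribution, uniformly on compacts. For each $x\neq0$ we have $\zeta^n_x\to\zeta_x$ in distribution.
\end{prop}

The first statement is \cite[Proposition 3.10]{Leh21}. The second is obtained for $x=1$ in the proof of \cite[Theorem 1.2]{Leh21}, and follows for other $x$ by scaling and reflection.

The aim of this section is the next proposition. Given a cell $U$, we fix $z\in U$ and let $U^n$ be the cell of $\gamma^n$ containing $z$. Let $\phi_U\colon\D\to U$ and $\phi^n_U\colon\D\to U^n$ be the conformal maps sending $0$ to $z$ with positive derivative.

\begin{prop}\label{prop:cells}
Consider a coupling in which $(\xi^n,O^n)\to(\xi,O)$ a.s. Along a subsequence, the following hold a.s.
\begin{enumerate}[(i)]
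\item For every cell $U$, we have $\phi_U^n\to\phi_U$ locally uniformly and $t(U^n)\to t(U)$. The preimages in $\partial\D$ of the marked points converge to that of the marked point of $U$, and $U^n$ has the type of $U$ for large $n$.
\item Let $\gamma(t)$ be a free point and let $U,U'$ be the two cells at it. For large $n$, the point $\gamma^n(t)$ lies on the loop $\partial U^n$ and its outer side lies on $\partial U'^n$. Its preimages under $\phi^n_U$ and $\phi^n_{U'}$ converge to those of $\gamma(t)$, which differ from the preimages of the marked points.
\end{enumerate}
\end{prop}

\subsection{Changing the target}

Suppose that $\xi^n\to\xi$ uniformly on compacts. Then $f^n_t(z)\to f_t(z)$ locally uniformly in $(t,z)$, and the hulls at bounded times are uniformly bounded. Moreover (see \cite[Lemma 2.4]{Leh21}),
\begin{equation}\label{eq:loewner}
\liminf\zeta^n_x\ge\zeta_x,\quad\text{and}\quad g^n_t\to g_t\text{ uniformly near $x$, locally uniformly in $t<\zeta_x$.}
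\end{equation}
We will turn such one-sided bounds into convergence as follows.

\begin{lemma}\label{lem:onesided}
If $Y^n\to Y$ in distribution and $\liminf Y^n\ge Y$ a.s., then $Y^n\to Y$ in probability.
\end{lemma}

\begin{proof}
The mean of $\arctan Y^n-\arctan Y$ tends to $0$, and so does the mean of its negative part.
\end{proof}

For rational $q>0$, let $d_q$ be the first zero of $\xi-O$ after $q$. Since $B$ changes sign immediately after $d_q$, we have $d^n_q\to d_q$ a.s. A \emph{chart} is a pair $(\sigma,x)$ of one of two kinds:
\begin{itemize}
\item a loop chart, where $\sigma=q$ and $x=(\xi_q+O_q)/2$;
\item a bubble chart, where $\sigma=d_q$ and $x-\xi_\sigma$ is a fixed non-zero rational.
\end{itemize}
Let $\zeta$ be the time at which $g_\sigma^{-1}(x)$ is swallowed. Let $\hat\tau$, $\hat K$ and $\hat\xi$ be the lifetime, final hull and driving function of the transformed chain in (E2), with $\hat\xi$ kept constant after $\hat\tau$. Then $(\psi\circ g_\sigma)^{-1}(\H\setminus\hat K)$ is a cell. It is swallowed at time $\zeta$, and its marked point corresponds to $\hat\xi_{\hat\tau}$. The same definitions apply to $\gamma^n$.

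\begin{lemma}\label{lem:chart}
For each chart, $(\hat\xi^n,\hat\tau^n,\zeta^n)\to(\hat\xi,\hat\tau,\zeta)$ in probability, with the uniform norm in the first coordinate.
\end{lemma}

\begin{proof}
We first show that $\zeta^n\to\zeta$ in probability and that $(\hat\xi^n,\hat\tau^n)\to(\hat\xi,\hat\tau)$ in distribution. By Proposition \ref{prop:leh}, \eqref{eq:loewner} and Lemma \ref{lem:onesided}, the swallowing time of a fixed point converges in probability in any coupling in which the driving functions converge. For a bubble chart, the Markov property at $\sigma$ then gives the first claim and (E2) gives the second. For a loop chart we have $\zeta^n=d^n_q\to d_q=\zeta$. By (E2), the transformed chain has, up to a reflection, the law of the part of the excursion after time $q$, rescaled so that $|\xi_q-O_q|=2$. This rescaled part converges a.s.

Next consider a time $t<\zeta$. The capacity of the transformed chain at this time is the integral in \cite[Lemma 2.5]{Leh21}. Its driving function is the image of $\xi_t$ under a M\"obius map that depends continuously on the value and first two derivatives of $g_t\circ g_\sigma^{-1}$ at $x$. By \eqref{eq:loewner}, both converge locally uniformly in $t<\zeta$. Hence a.s.\ $\liminf\hat\tau^n\ge\hat\tau$ and $\hat\xi^n\to\hat\xi$ locally uniformly on $[0,\hat\tau)$. Lemma \ref{lem:onesided} gives $\hat\tau^n\to\hat\tau$ in probability. Finally, convergence in distribution makes the $\hat\xi^n$ equicontinuous in probability, so their convergence extends up to $\hat\tau$.
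\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
Take a subsequence along which Lemma \ref{lem:chart} holds a.s.\ for all charts.

We check that every cell $U$ comes from a chart. By (E1), no cell is swallowed during an excursion, and only the inside of the loop is swallowed at its end. So loops come from loop charts. If $U$ is a bubble, then $t(U)$ is an increasing limit of times $d_q$. Choose $\sigma=d_q<t(U)$ so that $\gamma([\sigma,t(U)])$ has smaller diameter than $U$, and take an accessible point of $\partial U$ outside this set. It equals $f_\sigma(y)$ for some real $y$ in the closure of $f_\sigma^{-1}(U)$. As $f_\sigma$ is continuous on $\overline\H$, it maps a half-disk around $y$ into $U$. Any non-zero rational near $y$ now gives a bubble chart for $U$.

By Lemma \ref{lem:chart}, the uniformizing maps of the cell of a chart converge, and so do its marked point and swallowing time. Its type is given by the kind of the chart and the sign of $x-\xi_\sigma$. This proves (i).

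For (ii), assume by symmetry that $U$ is a right loop. Let $d=t(U)$ and take a rational $q\in(t,d)$. Let $y_-$ be the image of the inner side of $\gamma(t)$ under $g_q$, and $y_+$ the image of its outer side under $g_d$. Thus $y_+$ is the right end of the image of the hull grown during $[t,d]$. No real point to the right of $\xi_t$ is swallowed during $[t,d]$, and $g_d\circ g_t^{-1}$ is increasing and $1$-Lipschitz there. The same holds for $\gamma^n$. Comparing with the image of $\xi_t+\epsilon$ and using \eqref{eq:loewner}, we get $y^n_+\to y_+$. In the same way $y^n_-\to y_-$.

Use the loop chart at $q$ for $U$, and a bubble chart with $\sigma=d$ and $x$ close to $y_+$ for $U'$. In these charts $\psi(y_-)$ and $\psi(y_+)$ are boundary points that are not swallowed by time $\hat\tau$. So (ii) follows from \eqref{eq:loewner} applied to $\hat\xi^n$.
\end{proof}

\section{Passing to the limit on quantum surfaces}\label{sec:limit}

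In this section we prove Theorem \ref{thm:main} with a different clock.

\begin{prop}\label{prop:count}
In the setting of Theorem \ref{thm:main}, a.s.\ the limit
\[
\q(t)=\lim_{\epsilon\to0}\frac\epsilon4\,\#\{U\colon t(U)\le t,\ \ell(U)\ge\epsilon\}
\]
exists for all $t$. Let $s(U)=\q(t(U))$ and $T_s=\inf\{t\colon\q(t)>s\}$. Then $\eta(s)=\gamma(T_s)$ is a continuous bijective parametrization of the trunk. With the clock $s$, statements (i)--(iii) of Theorem \ref{thm:main} hold with intensity $ds\,\ell^{-2}d\ell\,P_\ell$ and with
\begin{equation}\label{eq:cauchy}
L_s=\pi C_s+\mu s,\qquad R_s=\pi C'_s-\mu s .
\end{equation}
\end{prop}

\subsection{Background on quantum surfaces}\label{sec:lqg}

Let $Q=2/\sqrt\kappa+\sqrt\kappa/2$. A quantum surface is a domain with a field and marked points, considered modulo the changes of coordinates $h^\phi=h\circ\phi+Q\log|\phi'|$. For $\kappa<4$, we let $\A_h$ and $\nu_h$ be the usual area and boundary length measures divided by $4-2\sqrt\kappa$. This changes Theorem \ref{thm:msw} only by a linear time change. For $\kappa=4$ they are the critical measures, normalized as in \cite{AHPS23}.

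The critical measures are locally determined by the field, have full support and no atoms, and a.s.\ do not charge a fixed Lebesgue null set. They are a.s.\ covariant under a fixed conformal map, which in the case of $\nu_h$ should extend analytically across the arc in question. Adding a constant $a$ to $h$ multiplies $\nu_h$ by $e^a$ and $\A_h$ by $e^{2a}$. See \cite{DRSV14} and \cite[Section 2]{HP21}. We use versions that are covariant under all automorphisms $m$ of the domain simultaneously. These are obtained by taking the common value of $m_*\nu_{h^m}$ for Haar almost every $m$, and likewise for $\A$.

The quantum half-plane is the wedge of weight $2$. In the strip coordinate $w=-\log z$, its field is the sum of the lateral part of a free boundary GFF and an independent function $X(\Re w)$. The two halves of $X$ are independent Brownian motions of speed $2$. For $t\ge0$, the process $X(-t)$ has drift $Q-\sqrt\kappa$, while $X(t)$ has the opposite drift and is conditioned to stay negative. For $\kappa=4$ the latter is minus a three-dimensional Bessel process. We call this the \emph{standard embedding}. The law of the surface does not change when a constant is added to the field. In particular its total area is infinite.

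\begin{prop}[\cite{AHPS23,AG21}]\label{prop:lqg}
As $\kappa\uparrow4$, the triple $(h,\A_h,\nu_h)$ converges in distribution to its critical counterpart, both for the half-plane in the standard embedding and for the marked disk of length $1$ in a suitable embedding in $\D$. The fields converge in $H^{-1}_{\mathrm{loc}}$, and the measures converge vaguely on $\overline\H$, respectively weakly on $\overline\D$. The total area of the disk has a bounded moment of order $3/4$.
\end{prop}

For the disk, the convergence is \cite[Lemma 4.5]{AHPS23}. The proof of that lemma starts with the same statement for the field on the strip in which both halves of $X$ are conditioned to stay negative. One half of this field is the half-plane field in the unit half-disk, and larger half-disks follow by adding a constant and rescaling. The moment bound holds because the area is a constant multiple of an inverse gamma variable with shape $4/\kappa$ \cite[Theorem 1.2]{AG21} and converges in distribution.

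\subsection{From vanishing asymmetry to drift}

Let $h^n$ be a half-plane field independent of $\gamma^n$, and let $\Pi^n$ be the point process of all its cells. An atom of $\Pi^n$ records a time, a type, a length, and a disk of length $1$ embedded as in Proposition \ref{prop:lqg}. Let $A^n(S)$ be the total area of the cells with time at most $S$. Let $\Pi$ be a Poisson point process with intensity $ds\,\ell^{-2}d\ell\,P_\ell$ for each type, and define $A(S)$ likewise. For now, we define $L_s-\mu s$ and $R_s+\mu s$ as the principal value sums of the signed lengths of the left and right atoms of $\Pi$ up to time $s$. Thus $(L,R)$ has the form \eqref{eq:cauchy}.

\begin{lemma}\label{lem:levy}
We have $(\Pi^n,L^n,R^n,(A^n(S))_{S\in\mathbb N})\to(\Pi,L,R,(A(S))_{S\in\mathbb N})$ in distribution. Here the point processes converge on each set $\{s\le S,\,\ell\ge\epsilon\}$, and $(L^n,R^n)$ converges in the Skorokhod topology.
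\end{lemma}

\begin{proof}
The intensities converge on these sets by Theorem \ref{thm:msw} and Proposition \ref{prop:lqg}. The coefficient of the right loops is
\[
a_n=-(1+\beta_n)\cos(\pi\alpha_n)=1+\mu(\alpha_n-1)+O((\alpha_n-1)^2).
\]
Since $R^n$ is centred, it is the sum of its jumps of size greater than $1$, the compensated sum of its other jumps, and a drift with coefficient
\[
-(a_n-1)\int_1^\infty\ell^{-\alpha_n}\,d\ell=-\frac{a_n-1}{\alpha_n-1}\longrightarrow-\mu .
\]
For $L^n$ the limit is $\mu$. It remains to bound the contribution of the atoms with $s\le S$ and $\ell<\epsilon$. Their contribution to $L^n$ and $R^n$ is a martingale with variance $O(\epsilon^{2-\alpha_n})$. By subadditivity of $x\mapsto x^{3/4}$, the moment of order $3/4$ of their total area is at most a constant times $\int_0^\epsilon\ell^{3/2-1-\alpha_n}d\ell$. Both bounds tend to $0$ with $\epsilon$, uniformly in $n$.
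\end{proof}

Fix $s_0>0$ and let $\hat h^n$ be the standard embedding of the unexplored surface at time $s_0$. Each of $(\xi^n,O^n)$, $(h^n,\A_{h^n},\nu_{h^n})$, $(\hat h^n,\A_{\hat h^n},\nu_{\hat h^n})$ and the tuple in Lemma \ref{lem:levy} converges in distribution, so they are jointly tight. By Skorokhod's theorem we may assume, along a subsequence, that they all converge a.s.\ and that Proposition \ref{prop:cells} applies. In the limit, $h$ and $\hat h$ are critical half-plane fields, $h$ is independent of $\gamma$, and $\hat h$ is independent of the restriction of $\Pi$ to $[0,s_0]$. In particular $\A_h(\gamma)=0$.

Each atom $e$ of $\Pi$ is the limit of atoms $e^n$ of $\Pi^n$. Since $A^n(S)\to A(S)$, we also have:
\begin{enumerate}
\item[($*$)] For all $S,\delta>0$ there is a finite set $F$ of atoms of $\Pi$ such that, for large $n$, every atom of $\Pi^n$ with time at most $S$ and area at least $\delta$ equals $e^n$ for some $e\in F$.
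\end{enumerate}

\subsection{Identifying the limit}

\begin{lemma}\label{lem:bij}
There is a bijection $U\mapsto e(U)$ from the cells of $\gamma$ to the atoms of $\Pi$ such that $e(U)^n$ is the atom of $U^n$ for large $n$. The atom $e(U)$ has the type of $U$, and its marked surface is $(U,h)$. The boundary measures of $U^n$, pulled back by $\phi^n_U$, converge weakly to that of $U$, pulled back by $\phi_U$.
\end{lemma}

\begin{proof}
Fix $U$. Since $t(U^n)$ converges, $U^n$ and all earlier cells lie in a fixed bounded set, so their total area is bounded. As $A(S)\to\infty$, the times of the atoms of $U^n$ are bounded. Also $\liminf\A_{h^n}(U^n)\ge\A_h(U)>0$. By ($*$), every subsequence has a further subsequence along which the atom of $U^n$ is $e^n$ for a fixed $e$.

Let $k^n\to k$ be the fields on $\D$ of these atoms, with constants added to give them their lengths. There are automorphisms $m_n$ of $\D$, matching the marked points, with
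\begin{equation}\label{eq:mob}
(h^n)^{\phi^n_U}=(k^n)^{m_n}.
\end{equation}
Suppose that the $m_n$ degenerate along a subsequence, and let $D$ be a closed disk in $\D$. Then $m_n(D)$ approaches $\partial\D$, which is not charged by $\A_k$. So $\A_{h^n}(\phi^n_U(D))=\A_{k^n}(m_n(D))\to0$, contradicting $\A_h(\phi_U(D^\circ))>0$. We may therefore assume that $m_n\to m$, and \eqref{eq:mob} gives $h^{\phi_U}=k^m$. Marked points and types match by Proposition \ref{prop:cells}. The pulled back area and boundary measures converge weakly on $\overline\D$, and in particular
\begin{equation}\label{eq:area}
\A_{h^n}(U^n)\to\A_h(U)=\text{area of }e .
\end{equation}
The atoms of $\Pi$ have distinct areas, so $e=e(U)$ does not depend on the subsequence.

If $U\neq U'$ and $e(U)=e(U')$, then $U^n=U'^n$ for large $n$. This gives $\liminf\A_{h^n}(U^n)\ge\A_h(U)+\A_h(U')$, contradicting \eqref{eq:area}. So the map is injective.

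Finally let $e$ be an atom with area $a$, and let $V^n$ be the cell of $e^n$. The cells of $\gamma$ have infinite total area, while each $A(S)$ is finite. Hence some $e(U)$ comes later than $e$, and the $V^n$ lie in a fixed closed half-disk $H$. Since $\A_h(\gamma\cup\R)=0$, there are finitely many cells $U_j$ and compact sets $D_j\subset U_j$ with $\A_h(H\setminus\bigcup_jD_j^\circ)<a$. For large $n$, the cell $V^n$ must then meet some $D_j$, and $D_j\subset U_j^n$. Thus $e=e(U_j)$ for some $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $s(U)$ denote for the moment the time of $e(U)$. The two clocks order the cells of $\gamma^n$ in the same way, so $s(U)<s(U')$ implies $t(U)\le t(U')$. The inequality is strict, because there are two loops with $s$-times in between, and they end at different capacity times. The law of large numbers for $\Pi$ now shows that $\q(t)$ exists and equals $\sup\{s(U)\colon t(U)\le t\}$. So the two definitions of $s(U)$ agree, $\Pi$ is the point process of the cells, and $T_s=\inf\{t(U)\colon s(U)>s\}$. This proves (ii).

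All $t(U)$ lie in $Z$, and every open interval meeting $Z$ contains infinitely many of them. Hence the closure of the range of $T$ is $Z$, and $T$ jumps exactly at the times $s(U)$ of the loops, across their excursion intervals. It follows that $s\mapsto\gamma(T_s)$ is continuous and traces $\eta$. It is injective because $\eta$ is simple and distinct loops have distinct roots.

Almost surely $T$ is continuous at $s_0$. If $s(U)<s_0<s(U')$, then $t(U^n)\le T^n_{s_0}\le t(U'^n)$ for large $n$. Therefore $t_n:=T^n_{s_0}$ tends to $t:=T_{s_0}$, and $h^n_{t_n}\to h_t$ as distributions. The field $h^n_{t_n}$ is obtained from $\hat h^n$ by a change of coordinates $z\mapsto r_nz$. With $H$ the unit half-disk, we get
\[
\A_{\hat h^n}(r_nH)=\A_{h^n}(f^n_{t_n}(H)).
\]
The right side is bounded away from $0$ and $\infty$, since the sets $f^n_{t_n}(H)$ are uniformly bounded and eventually contain a fixed ball. So $r_n$ is bounded away from $0$ and $\infty$. Taking a limit point shows that $h_t$ is an embedding of the surface $\hat h$, which proves (i). It also shows that $\nu_{h^n_{t_n}}\to\nu_{h_t}$ vaguely.

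By \eqref{eq:loewner}, we can now pass to the limit in \eqref{eq:R} for each large $x$. Thus $R_{s_0}$ is the change in right boundary length, and similarly for $L_{s_0}$. These statements concern only the law of $(h,\gamma)$, and $s_0$ was arbitrary. This proves (iii).
\end{proof}

The same coupling shows how the cells are attached to each other and to $\R$.

\begin{lemma}\label{lem:match}
The following hold a.s.
\begin{enumerate}[(i)]
\item Let $p$ be a free point of a right loop, and let $U,U'$ be the two cells at $p$. Let $y$ and $y'$ be the counterclockwise boundary lengths from the marked points of $U$ and $U'$ to $p$. Then, with $v=R_{s(U)-}+y$,
\[
s(U')=\inf\{s>s(U)\colon R_s<v\}\quad\text{and}\quad y'=R_{s(U')-}-v .
\]
The same holds for left loops, with $L$ and clockwise lengths.
\item For rational $x<0$, the trunk first hits $(-\infty,x]$ at time $\inf\{s\colon L_s<-\nu_h([x,0])\}$.
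\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=\gamma(t)$, and define $y^n,y'^n,v^n$ using $\gamma^n(t)$. As long as this point lies on the right boundary of the unexplored surface, $R^n$ minus the boundary length from the tip to the point is constant. When the loop has just been traced, this length is $\ell(U^n)-y^n$, since for $\kappa<4$ the lengths on the two sides of a loop agree \cite{She16}. So the constant is $v^n$. Just before $U'^n$ is cut off, the length is $y'^n$.

By Proposition \ref{prop:cells}(ii) and Lemma \ref{lem:bij}, we have $y^n\to y$ and $y'^n\to y'<\ell(U')$. In the limit, $R\ge v$ on $[s(U),s(U'))$ and $R_{s(U')-}=v+y'$. Hence $R_{s(U')}<v$, which gives (i).

For (ii), let $U$ be the bubble adjacent to $x$. Since loops avoid $\R$, the hitting time is $s(U)$. The same argument gives $L\ge-\nu_h([x,0])$ before $s(U)$ and $L_{s(U)}\le-\nu_h([x,0])$. Replacing $x$ by a slightly smaller rational shows that the last inequality is strict.
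\end{proof}

\section{Recovering the surface from its cells}\label{sec:meas}

As in \cite{She16,DMS21}, we will compare two surfaces with the same pieces and then use removability. Kavvadias, Miller and Schoug \cite[Theorem 1.1]{KMS22} proved that, for a chordal $\SLE_4$, a.s.\ every homeomorphism $\H\to\H$ that is conformal off the curve is conformal. We need a local form of this.

\begin{lemma}\label{lem:rem}
Almost surely the following holds when $\Gamma$ is a loop of $\gamma$ and $p$ is a free point of it, and also when $\Gamma=\eta$ and $p\in\eta\cap\H$. A continuous injection defined near $p$ that is conformal off $\Gamma$ is conformal near $p$.
\end{lemma}

\begin{proof}
By (E1) for the loops, and by Girsanov's theorem for the trunk away from $\R$, it suffices to treat a chordal $\SLE_4$. Reveal the curve up to a rational time, and then its reversal up to a rational time. By reversibility \cite{Zha08}, the middle part is an $\SLE_4$ in the remaining domain $D$. Let $N$ be a rational ball. On the event that the middle part lies in $N$, its law is absolutely continuous with respect to that of an $\SLE_4$ in the relevant component $D'$ of $D\cap N$ \cite{LSW03}. By \cite{KMS22} and the Riemann mapping theorem, every bounded continuous injection on $D'$ that is conformal off the middle part is conformal. This holds a.s.\ for all these countably many choices. Each point of the curve in $\H$ lies in arbitrarily small domains $D'$ of this kind.
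\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas} for the clock $s$]
Let $(h,\gamma)$ and $(\tilde h,\tilde\gamma)$ be conditionally independent given $\Pi$, both in the standard embedding. They share $(L,R)$, and it suffices to show that they are equal. For each cell $U$ there is an isomorphism $\Phi_U\colon U\to\tilde U$ of marked quantum surfaces. It preserves boundary lengths, and it extends continuously to the prime ends because $\tilde\gamma$ is a curve. Together these maps define a bijection $\Phi\colon\H\setminus\gamma\to\H\setminus\tilde\gamma$.

We first extend $\Phi$ across the loops. Let $U,U'$ be the two cells at a free point $p$, and parametrize $\partial U$ and $\partial\tilde U$ by length from the root. The parameters $y$ that give a free point in both copies form an open dense set. For such a $y$, Lemma \ref{lem:match}(i) expresses the adjacent bubble, and the position of the point on its boundary, in terms of $y$ and $(L,R)$. So $\Phi_U$ and $\Phi_{U'}$ agree on a dense subset of the common arc near $p$, and hence on all of it. The resulting map near $p$ is continuous and injective, so it is conformal by Lemma \ref{lem:rem}. Its image is open and meets only two cells, so it avoids $\R$ and $\tilde\eta$. Exchanging the two copies, we find that $\Phi$ extends to a conformal bijection $\H\setminus\eta\to\H\setminus\tilde\eta$.

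Next we extend $\Phi$ across the trunk. Let $V$ be a left bead whose boundary consists of $\eta([a,b])$ and a real interval. Since beads are Jordan domains, $\Phi|_V$ extends continuously to $\overline V$. The left loops $U$ with $s(U)\in(a,b)$ lie in $V$, and $\Phi_U$ maps the root $\eta(s(U))$ to $\tilde\eta(s(U))$. These times are dense, so the extension maps $\eta(s)$ to $\tilde\eta(s)$ for all $s\in[a,b]$. The same holds for right beads. Thus $\Phi$ extends to a continuous injection on $\H$. By invariance of domain and symmetry, it is a homeomorphism of $\H$. It is conformal by Lemma \ref{lem:rem}. Since it maps $\eta(s)$ to $\tilde\eta(s)$, it fixes $0$ and $\infty$ and is a dilation.

The distribution $h-\tilde h^\Phi$ is supported on $\gamma$ and belongs to $H^{-\epsilon}_{\mathrm{loc}}$ for every $\epsilon>0$. A closed set of Hausdorff dimension less than $2-2\epsilon$ has zero $(\epsilon,2)$-capacity and supports no non-zero such distribution \cite{AH96}. Hence $h=\tilde h^\Phi$. Both fields are in the standard embedding, so $\Phi$ is the identity.
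\end{proof}

\section{The length of the trunk and the end of the proof}\label{sec:trunk}

It remains to compare $s$ with the length of the trunk. We will show that the two are proportional and find the constant from a symmetry. A left bead has two marked points, which separate its \emph{real side} from its \emph{trunk side}. To \emph{flip} a bead means to replace it, as a quantum surface, by its mirror image, thereby exchanging the two sides.

\begin{lemma}\label{lem:flip}
The law of the ordered family of left beads is unchanged when all of them are flipped.
\end{lemma}

\begin{proof}
Let $\kappa'_n=16/\kappa_n$ and let $\eta^n\sim\SLE_{\kappa'_n}(\rho,\kappa'_n-6-\rho)$ be independent of $h^n$. For large $n$, the components of $\H\setminus\eta^n$ with a boundary interval on $\R_-$ are the beads of a thin quantum wedge of weight $\kappa_n-2+\kappa_n\rho/4$ \cite[Section 1.4]{DMS21}. The beads of a wedge are flip invariant by their definition. We show that they converge.

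By \cite[Propositions 2.6 and 2.13]{Leh21}, the driving function of $\eta^n$, the two ends of the image of its hull, and the swallowing time of a fixed real point converge jointly in distribution to those of $\eta$. Couple so that the driving functions and $(h^n,\A_{h^n})$ converge a.s. These curves are target invariant \cite{SW05}, so the proof of Lemma \ref{lem:chart} applies with $\sigma=0$ and any rational $x\neq0$. The ends of the image of the transformed hull converge too, since \eqref{eq:loewner} bounds each of them from one side and Lemma \ref{lem:onesided} applies. Hence, along a subsequence, every bead $V$ of $\eta$ is the limit of components $V^n$ as in Proposition \ref{prop:cells}(i), together with both marked points and the swallowing time.

Distinct beads have distinct swallowing times, so their approximations are eventually distinct. Up to an arbitrarily small error, the area of a bounded set is carried by compact subsets of finitely many beads. As at the end of the proof of Lemma \ref{lem:bij}, it follows that $\A_{h^n}(V^n)\to\A_h(V)$, and that no other component in a bounded set keeps a positive area.

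Fix $\delta>0$. By invariance under adding constants to $h$, a.s.\ no bead has area $\delta$ and infinitely many left beads have larger area. So for each $j$, the $j$th left bead of $\eta^n$ with area greater than $\delta$ converges to that of $\eta$. Embed each such bead in the strip, translated so that a point sampled from its area measure has real part $0$. The embedded fields converge jointly in distribution, and the whole procedure commutes with flipping. Letting $\delta\to0$ proves the lemma.
\end{proof}

In particular, the trunk side of each left bead carries a finite boundary measure with full support. These measures together define a measure $\lambda$ on the times $s\in[0,\infty)$, which is the length of the trunk seen from the left. The next proof follows the argument by scaling and ergodicity in \cite{She16}.

\begin{lemma}\label{lem:linear}
There is a constant $v\in(0,\infty)$ such that $\lambda(ds)=v\,ds$ a.s.
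\end{lemma}

\begin{proof}
Let $V$ be a left bead. For each loop $U$ in $V$, remove from $V$ the closure of the union of $U$ and all earlier loops. Let $\mathcal V$ be the countable family of all components obtained in this way. We claim that a.s.\ the loops touch the trunk side in a set of zero length, and that the boundary measures of $V$ and of any $V'\in\mathcal V$ agree on each open arc of the trunk side near which the two domains coincide.

Suppose that the loops were reflected inside $V$, so as to be attached to the real side. Both claims would then concern $\nu_h$, and null sets and conformal maps independent of $h$, so they would hold by Section \ref{sec:lqg}. By (E3), in the strip embedding the loops are independent of the embedded field. Lemma \ref{lem:flip} therefore gives the claims as stated.

Fix $s>0$. Given $h$, the time $T_s$ is a stopping time at which $B$ vanishes. By (E1) and Proposition \ref{prop:count}, the unexplored surface decorated by the future of $\gamma$ has the law of the original decorated surface. Its cells are the atoms of $\Pi$ after time $s$. We check that its trunk length is the restriction of $\lambda$ to $(s,\infty)$.

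Let $V'$ be one of its left beads, with trunk side $\eta((a,b))$, and let $V\supset V'$ be a left bead of $\eta$. If $\eta(a)\in\R_-$, then $V'=V$. Otherwise $\eta(a)$ lies on a left loop $U$ with $s(U)<s$. A crosscut of $V$ through $U$ from its root to $\eta(a)$ separates $V'$ from the loops in $V$ with times in $(s(U),s]$. So $V'\in\mathcal V$. In both cases the two measures agree on $(a,b)$. At the remaining times the trunk is on $\R_-$ or on a left loop, and neither measure charges these times.

By Section \ref{sec:meas}, $\lambda([j,j+1])$ is therefore a fixed function of $\Pi$ shifted by $j$. This sequence is ergodic, so $\lambda([0,j])/j$ tends a.s.\ to a constant $v\in[0,\infty]$. Adding $\log j$ to $h$ multiplies both the clock and the length by $j$. Hence $\lambda([0,j])/j$ has the law of $\lambda([0,1])$, which must then equal $v$. By scaling and stationarity, $\lambda([a,b])=v(b-a)$ for all rational $0\le a<b$. The trunk side of a bead has finite positive length, so $0<v<\infty$.
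\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:meas}]
Let $r=\sqrt{\pi^2+\mu^2}=\pi/\cos c$. We show that $v=r$.

By Lemma \ref{lem:match}(ii), the left beads correspond to the excursions of $L$ above its running infimum. The duration of the excursion is the $s$-duration of the trunk side, and the final jump of the infimum is the length of the real side. These pairs are the jumps of the descending ladder time and ladder height processes of $L$.

By \eqref{eq:cauchy}, the variable $-L_s/s$ has density $p(x)=(x^2+2\mu x+r^2)^{-1}$. By Fristedt's formula \cite[Chapter VI]{Ber96}, with a suitable normalization of local time, the joint Laplace exponent of the two ladder processes at $(\theta_1,\theta_2)$ is
\[
\exp\left(\int_0^\infty\frac{ds}s\int_0^\infty\bigl(e^{-s}-e^{-s(\theta_1+\theta_2x)}\bigr)p(x)\,dx\right)
=\exp\left(\int_0^\infty\log(\theta_1+\theta_2x)\,p(x)\,dx\right).
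\]
Let $a=\int_0^\infty p(x)\,dx\in(0,1)$. The measure $p(x)\,dx$ on $(0,\infty)$ is invariant under $x\mapsto r^2/x$, so $\int_0^\infty\log(x)p(x)\,dx=a\log r$. The ladder time and ladder height are thus stable subordinators with Laplace exponents $\theta_1^a$ and $(r\theta_2)^a$.

Consider the left beads that come before the first one with area greater than $1$. By Lemma \ref{lem:linear} and the law of large numbers for small jumps, among these beads a.s.
\[
\lim_{\epsilon\to0}\frac{\#\{\text{beads whose real side has length at least }\epsilon\}}{\#\{\text{beads whose trunk side has length at least }\epsilon\}}=\Bigl(\frac rv\Bigr)^{a}.
\]
Flipping inverts this ratio, so Lemma \ref{lem:flip} forces $v=r$.

Reflection in the imaginary axis replaces $\mu$ by $-\mu$ and leaves $r$ unchanged. So the length of the trunk seen from the right is also $r\,ds$. The clock in Theorem \ref{thm:main} is therefore $u=rs$. Since $\pi/r=\cos c$ and $\mu/r=\sin c$, Proposition \ref{prop:count} becomes Theorem \ref{thm:main}, and the result of Section \ref{sec:meas} becomes Theorem \ref{thm:meas}.
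\end{proof}

\begin{thebibliography}{AHPS23}

\bibitem[AH96]{AH96} D. R. Adams and L. I. Hedberg. \emph{Function spaces and potential theory}. Springer, 1996.

\bibitem[AG21]{AG21} M. Ang and E. Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem[AG23]{AG23} M. Ang and E. Gwynne. Critical Liouville quantum gravity and CLE$_4$. arXiv:2308.11835.

\bibitem[AHPS23]{AHPS23} J. Aru, N. Holden, E. Powell and X. Sun. Brownian half-plane excursion and critical Liouville quantum gravity. \emph{J. Lond. Math. Soc.} 107, 2023. arXiv:2109.00275.

\bibitem[Ber96]{Ber96} J. Bertoin. \emph{L\'evy processes}. Cambridge University Press, 1996.

\bibitem[BCM18]{BCM18} T. Budd, N. Curien and C. Marzouk. Infinite random planar maps related to Cauchy processes. \emph{J. \'Ec. polytech. Math.} 5, 2018.

\bibitem[DMS21]{DMS21} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

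\bibitem[DRSV14]{DRSV14} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330, 2014.

\bibitem[HP21]{HP21} N. Holden and E. Powell. Conformal welding for critical Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem[Kam23]{Kam23} E. Kammerer. Distances on the CLE$_4$, critical Liouville quantum gravity and $3/2$-stable maps. arXiv:2311.08571.

\bibitem[KMS22]{KMS22} K. Kavvadias, J. Miller and L. Schoug. Conformal removability of SLE$_4$. arXiv:2209.10532.

\bibitem[LSW03]{LSW03} G. Lawler, O. Schramm and W. Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem[Leh21]{Leh21} M. Lehmkuehler. The trunks of CLE(4) explorations. arXiv:2107.05310.

\bibitem[Mil21]{Mil21} J. Miller. Tightness of approximations to the chemical distance metric for simple conformal loop ensembles. arXiv:2112.08335.

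\bibitem[MSW17]{MSW17} J. Miller, S. Sheffield and W. Werner. CLE percolations. \emph{Forum Math. Pi} 5, 2017.

\bibitem[MSW21]{MSW21} J. Miller, S. Sheffield and W. Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem[MSW22]{MSW22} J. Miller, S. Sheffield and W. Werner. Simple conformal loop ensembles on Liouville quantum gravity. \emph{Ann. Probab.} 50, 2022. arXiv:2002.05698.

\bibitem[SW05]{SW05} O. Schramm and D. B. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11, 2005.

\bibitem[She09]{She09} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.

\bibitem[She16]{She16} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44, 2016.

\bibitem[Zha08]{Zha08} D. Zhan. Reversibility of chordal SLE. \emph{Ann. Probab.} 36, 2008.

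\end{thebibliography}

\end{document}
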